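\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage[colorlinks=true, allcolors=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\FRA}{\mathsf{FRA}}
\newcommand{\SP}{\mathsf{SP}}
\newcommand{\BI}{\mathsf{BI}}
\newcommand{\RCA}{\mathsf{RCA}_0}
\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\ATR}{\mathsf{ATR}_0}
\newcommand{\OT}{\mathrm{OT}}
\newcommand{\At}{\mathrm{At}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\last}{\mathrm{last}}
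\newcommand{\cat}{{}^\frown}

\title{A Shift Principle for Fra\"iss\'e's Conjecture and Its Unprovability from Bar Induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fra\"iss\'e's conjecture, proved by Laver, states that the countable linear orders are well-quasi-ordered by embeddability. It implies $\ATR$, and it has long been conjectured to be equivalent to $\ATR$. We show that it is much stronger. Over $\RCA$ it implies that the Bachmann-Howard ordinal is well-founded, and even that every set lies in a countable coded $\omega$-model of Bar Induction ($\BI$). Hence it is provable neither in $\ATR$ nor in $\BI$. We also prove that over $\ACA$ it is equivalent to the statement that the antichain with three elements is a $\Delta^0_2$-better-quasi-order. The proof passes through a principle about colourings that are constant along the shifts of an infinite set. Its main step replaces the minimal bad sequence argument by approximations that stabilize inside finite sets of subterms.
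\end{abstract}

\section{Introduction}
Theorems about well-quasi-orders are among the main sources of logical strength in combinatorics, and the oldest of them to resist classification in reverse mathematics concerns linear orders. It was conjectured by Fra\"iss\'e \cite{fraisse} and proved by Laver \cite{laver}:
\[ \FRA:\quad \text{for every sequence $L_0,L_1,\dots$ of countable linear orders, some $L_i$ embeds into some $L_j$ with $i<j$.} \]

Shore \cite{shore} showed that $\FRA$ implies $\ATR$ over $\RCA$ (see also Freund and Manca \cite{freundmanca} on the base theory). The conjecture that $\FRA$ is provable in $\ATR$, and is thus equivalent to it, goes back to Clote \cite{clote}. The problem is discussed in \cite[Section X.3]{simpson} and is on Montalb\'an's list of open questions \cite{montalbanopen}. Montalb\'an \cite{montalbanjullien} showed that $\FRA$ is equivalent to several other statements about linear orders and labelled trees. Marcone and Montalb\'an \cite{marconemontalban} found that its restriction to orders of finite Hausdorff rank corresponds to the predicative ordinal $\varphi_2(0)$.

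Later progress has been on upper bounds. Montalb\'an \cite{montalbanpi} proved $\FRA$ in $\Pi^1_1\textsf{-CA}_0$. He did so by deriving it in $\ATR$ from the statement that $\mathbf 3$, the antichain with three elements, is a $\Delta^0_2$-better-quasi-order ($\Delta^0_2$-bqo). Freund \cite{freundI} lowered the bound to a partially impredicative principle $\Pi^1_1\textsf{-CA}^\Gamma_0$. Freund, Kowalik and Manca \cite{fkm} recently characterized that principle by the well-ordering principle for $\Lambda\mapsto\psi(\Gamma_{\Omega+\Lambda})$. To our knowledge, no lower bound beyond Shore's was known.

In this paper we refute the conjectured equivalence. Recall that $\BI$ is $\ACA$ together with transfinite induction for all formulas along all well-orders. It contains $\ATR$, and its proof-theoretic ordinal is the Bachmann-Howard ordinal.

\begin{theorem}\label{thm main}
Over $\RCA$, Fra\"iss\'e's conjecture implies that the Bachmann-Howard ordinal is well-founded, and that every set is contained in a countable coded $\omega$-model of $\BI$. In particular, $\FRA$ is provable neither in $\ATR$ nor in $\BI$.
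\end{theorem}

The proof goes through a \emph{shift principle} $\SP$ (Definition \ref{def sp}). It says that every finite $\Delta^0_2$ colouring of the infinite subsets of $\N$ is constant on the successive shifts of some infinite set. This principle turns out to have exactly the strength of $\FRA$, so that the sufficient condition found by Montalb\'an is also necessary.

\begin{theorem}\label{thm equiv}
Over $\ACA$ the following are equivalent:
\begin{enumerate}
    \item Fra\"iss\'e's conjecture;
    \item the shift principle $\SP$;
    \item $\mathbf 3$ is a $\Delta^0_2$-bqo.
\end{enumerate}
\end{theorem}

On the technical level, both theorems rest on the following two lemmas, whose proofs are self-contained. Here $\OT_\Lambda$ is the Bachmann-Howard notation system relativized to a linear order $\Lambda$ (Definition \ref{def OT}).

\begin{lemma}\label{lem A}
Over $\ACA$, $\FRA$ implies $\SP$.
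\end{lemma}

\begin{lemma}\label{lem B}
Over $\ACA$, $\SP$ implies that $\OT_\Lambda$ is a well-order for every well-order $\Lambda$.
\end{lemma}

We prove Lemma \ref{lem A} in Sections \ref{section shift} and \ref{section orders}, and Lemma \ref{lem B} in Section \ref{section BH}. The theorems are derived in Section \ref{section consequences}.

\subsection{On the role of finite approximations}
The natural proof that a system of collapsing terms is well-founded uses a minimal bad sequence in the sense of Nash-Williams \cite{nashwilliams}. One starts with a descending sequence, and at each step one picks a smallest term from which a descending sequence can be continued. This is a $\Sigma^1_1$ condition, and a $\Delta^0_2$ colouring cannot evaluate it.

To get around this we use finite approximations, which also appear in the analysis of $\BI$ by Pakhomov and Lazar \cite[Section 4]{pakhomovlazar}. They prove that the theories denoted in their reflection calculus are linearly ordered. To handle a formula of limit form, they replace it by a sequence of approximations and evaluate these in a \emph{finite} model built from the subformulas of another formula. As the model is finite, a single witness serves infinitely many approximations, and from this the limit is recovered. Our treatment of the minimal bad sequence resembles this. We approximate it by finite descending sequences, and we evaluate these in the finite sets of subterms of the given terms. No theorem of \cite{pakhomovlazar} is needed, and the statement that we use is the following.

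\begin{proposition}[$\ACA$]\label{prop least}
Let $F_0,F_1,\dots$ be non-empty finite subsets of a linear order, with $\max F_i>\max F_{i+1}$ for all $i$. For $i\leq n$ define $g^n_i\in F_i$ by downward recursion on $i$:
\[ g^n_n=\min F_n,\qquad g^n_i=\min\{z\in F_i\mid z>g^n_{i+1}\}\quad(i<n). \]
Then for each $i$ the sequence $(g^n_i)_{n\geq i}$ is eventually constant. Its final values $g_i$ have the following properties:
\begin{enumerate}
    \item $g_i=\min\{z\in F_i\mid z>g_{i+1}\}$;
    \item if $z_j>z_{j+1}>\dots$ is an infinite sequence with $z_i\in F_i$ for all $i\geq j$, then $g_i\leq z_i$ for all $i\geq j$.
\end{enumerate}
\end{proposition}
\begin{proof}
The minima exist, since $\max F_i>\max F_{i+1}\geq g^n_{i+1}$. We have $g^n_n\leq g^{n+1}_n$, and downward induction on $i$ gives $g^n_i\leq g^{n+1}_i$ for all $i\leq n$. As $F_i$ is finite, the sequence $(g^n_i)_{n\geq i}$ stabilizes. Property 1 is the defining equation for large $n$. For property 2, fix $n\geq j$. We have $g^n_n\leq z_n$. If $j\leq i<n$ and $g^n_{i+1}\leq z_{i+1}$, then $z_i>g^n_{i+1}$, and hence $g^n_i\leq z_i$. So $g^n_i\leq z_i$ for $j\leq i\leq n$, and we let $n$ grow.
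\end{proof}

The sequence $(g_i)$ is minimal only in a weak sense, because the competing sequences in property 2 may not skip any of the sets $F_i$. In exchange, each $g_i$ is the limit of a computable sequence, and it depends only on the tail $F_i,F_{i+1},\dots$. These two features let us use $(g_i)$ to define a colouring. The shift principle then produces a competing sequence that skips nothing.

\section{Convergent colourings and the shift principle}\label{section shift}
In this section we introduce $\SP$ and reduce it to a statement about three colours. In Sections \ref{section shift}--\ref{section BH} we reason in $\ACA$. For background on subsystems of second-order arithmetic we refer to \cite{simpson}.

\subsection{The shift principle}
We identify subsets of $\N$ with their increasing enumerations. The letters $s,r$ range over finite sets, and $X$ ranges over infinite sets. We write $X[n]$ for the first $n$ elements of $X$. We write $s\sqsubseteq r$ if $s$ is an initial segment of $r$, and $s\sqsubset r$ if it is a proper one. The \emph{shifts} $s^{-i}$ and $X^{-i}$ are obtained by deleting the first $i$ elements, where $s^{-i}$ is empty if $s$ has at most $i$ elements. Note that $X[n]^{-i}=X^{-i}[n-i]$ for $i\leq n$.

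\begin{definition}\label{def colouring}
A \emph{$k$-colouring} is a function $c$ from the finite subsets of $\N$ to $\{0,\dots,k-1\}$.
\begin{itemize}
    \item It is \emph{convergent} if for every infinite $X$ the sequence $(c(X[n]))_{n\in\N}$ is eventually constant. We then denote the final value by $c(X)$.
    \item It is \emph{proper} if $c(s)\neq c(s^{-1})$ for every non-empty $s$.
\end{itemize}
\end{definition}

\begin{definition}\label{def sp}
The \emph{shift principle} $\SP$ states that for every $k$ and every convergent $k$-colouring $c$ there is an infinite $X$ with
\[ c(X)=c(X^{-1})=c(X^{-2})=\dots. \]
We say that \emph{$\mathbf 3$ is a $\Delta^0_2$-bqo} if for every convergent $3$-colouring $c$ there is an infinite $X$ with $c(X)=c(X^{-1})$.
\end{definition}

\begin{remark}
By the limit lemma, the maps $X\mapsto c(X)$ are exactly the boldface $\Delta^0_2$ maps with finitely many values. Indeed, suppose that such a map takes the value $i$ at $X$ iff $\exists m\,\forall n\,R(i,m,X[n])$. Let $c(s)$ be the first component of the least pair $(i,m)$ not refuted by an initial segment of $s$, with the search bounded by the length of $s$. Then $c$ converges to the given map. So our definition agrees with that of \cite{montalbanpi}. The principle $\SP$ is a weak consequence of the $\Delta^0_2$-Ramsey theorem, of which another weak version is used in \cite{freundI}.
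\end{remark}

\subsection{Reduction to three colours}
The next proof uses the familiar device of colouring the shift graph by the distance to the next marker (cf.\ \cite{kst}). What matters for us is that the resulting colouring is proper on \emph{finite} sets, and not only in the limit.

\begin{lemma}\label{lem three}
The following are equivalent:
\begin{enumerate}
    \item $\SP$;
    \item $\mathbf 3$ is a $\Delta^0_2$-bqo;
    \item there is no proper convergent $3$-colouring.
\end{enumerate}
\end{lemma}
\begin{proof}
It is clear that 1 implies 2. If $f$ is proper and convergent, then $f(X[n+1])\neq f(X^{-1}[n])$ for all $n$, and so $f(X)\neq f(X^{-1})$. Hence 2 implies 3.

Now let $c$ be a convergent $k$-colouring for which $\SP$ fails. Call a finite set $s$ \emph{marked} if
\[ c(s)\leq c(s^{-1})\quad\text{and}\quad c(s^{-1})>c(s^{-2}). \]
The empty set is not marked, and $s$ and $s^{-1}$ are never both marked. We put $f(\emptyset)=1$, and for non-empty $s$ we define
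\[ f(s)=\begin{cases}
0 & \text{if $s$ is marked,}\\
1 & \text{if $s$ is not marked and $f(s^{-1})\neq1$,}\\
2 & \text{if $s$ is not marked and $f(s^{-1})=1$.}
\end{cases} \]
Then $f$ is a proper $3$-colouring.

To see that $f$ is convergent, fix $X$ and let $a_i=c(X^{-i})$. The sequence $(a_i)$ is not eventually constant, since otherwise a shift of $X$ would witness $\SP$ for $c$. It is not strictly decreasing, so $a_j\leq a_{j+1}$ for some $j$. As it is bounded and not eventually constant, there is a least $i\geq j$ with $a_{i+1}>a_{i+2}$. For this $i$ we have $a_i\leq a_{i+1}>a_{i+2}$.

For all large $n$ we have $c(X[n]^{-l})=a_l$ for every $l\leq i+2$. For these $n$ the set $X[n]^{-i}$ is marked, and whether $X[n]^{-l}$ is marked for $l<i$ does not depend on $n$. This information determines $f(X[n])$. Thus 3 fails.
\end{proof}

\section{Linear orders from colourings}\label{section orders}
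In this section we turn a proper convergent $3$-colouring into a counterexample to $\FRA$. Subsection \ref{subsec signed} associates linear orders with the elements of a signed partial order. In Subsection \ref{subsec gadgets} we build a signed partial order from the colouring, simulating three colours by two signs. Subsection \ref{subsec bad} shows that the resulting sequence of linear orders is bad.

\subsection{Signed orders and their linear orders}\label{subsec signed}
The material of this subsection is a variant of Montalb\'an's correspondence between signed trees and indecomposable linear orders \cite{montalbanjullien}, which builds on \cite{laver}. We prove the one direction that we need.

\begin{definition}
A \emph{signed order} is a non-empty countable partial order $(S,\prec)$ without infinite descending sequences, in which every element has a sign $+$ or $-$.
\end{definition}

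Fix a signed order $S$, and an enumeration $q_0,q_1,\dots$ of $S$ in which every element occurs infinitely often. For $p\in S$ we want $L(p)$ to be an $\omega$-sum or an $\omega^*$-sum, according to the sign of $p$. Its summands should be single points and infinitely many copies of each $L(q)$ with $q\prec p$. The following definition achieves this without transfinite recursion.

\begin{definition}\label{def L}
Let $p\in S$. A \emph{$p$-address} is a sequence $a=(n_1,\dots,n_k)$, with $k\geq0$, such that $p\succ q_{n_1}\succ\dots\succ q_{n_k}$. We put $\last(a)=q_{n_k}$ if $k>0$, and $\last(a)=p$ if $k=0$. The \emph{sign of $a$} is the sign of $\last(a)$.

The points of $L(p)$ are the sequences $a\cat n$ such that $a$ is a $p$-address and $a\cat n$ is not. Two distinct points have a longest common initial segment $a$. It is an address, and the two points continue it with distinct numbers. We order the points in the same way as these numbers if $a$ has sign $+$, and in the opposite way if $a$ has sign $-$.
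\end{definition}

For an address $a$, let $I_a$ be the interval of all points that extend $a$. It is infinite, because $q_n=\last(a)$ for infinitely many $n$. It is the $\omega$-sum (for sign $+$) or the $\omega^*$-sum (for sign $-$) of its \emph{summands}. The summand with index $n$ is $I_{a\cat n}$ if $a\cat n$ is an address, and the single point $a\cat n$ otherwise. A \emph{tail} of $I_a$ is the union of all summands with index at least $N$, for some $N$. By moving \emph{outwards} in $I_a$ we mean moving to the right if $a$ has sign $+$, and to the left otherwise.

\begin{lemma}\label{lem reply}
Suppose that $L(p)$ embeds into $L(p')$. Then there is a function $H$ from $p$-addresses to $p'$-addresses such that for every $p$-address $a$:
\begin{enumerate}[label=(\roman*)]
    \item $H(a)$ has the same sign as $a$;
    \item for every $q\prec\last(a)$ there is an $n$ such that $q_n=q$ and $H(a\cat n)$ properly extends $H(a)$.
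\end{enumerate}
\end{lemma}
\begin{proof}
Let $e$ be an embedding. Given $a$, consider the $p'$-addresses $b$ such that $e$ maps some tail of $I_a$ into $I_b$. The empty address is among them. Any two of them are comparable under extension, since any two tails intersect. As $S$ has no infinite descending sequence, there is a longest one, and we take it as $H(a)$. This definition is arithmetical in $e$.

Let $b=H(a)$, and let $J$ be a tail of $I_a$ that is mapped into $I_b$. For $z\in J$, let $\nu(z)$ be the index of the summand of $I_b$ that contains $e(z)$. As $z$ moves outwards, $\nu(z)$ weakly increases if $a$ and $b$ have the same sign, and it weakly decreases otherwise.

(i) If the signs were different, $\nu$ would be constant on some tail of $I_a$. This tail is infinite, so it would be mapped into a summand of the form $I_{b\cat m}$. That contradicts the choice of $b$.

(ii) Choose $n$ with $q_n=q$ so large that $I_{a\cat n}\subseteq J$. By (i), the values of $\nu$ on $I_{a\cat n}$ are bounded by its value at any point of the summand of $I_a$ with index $n+1$. Thus $\nu$ is monotone on $I_{a\cat n}$ and takes only finitely many values there. So it is constant on a tail of $I_{a\cat n}$, whatever the sign of $q$ is. This tail is infinite, and hence it is mapped into a summand of the form $I_{b\cat m}$. Therefore $H(a\cat n)$ extends $b\cat m$.
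\end{proof}

We will use the lemma as a strategy in a game. We start at $p_0=p$ and choose elements $p_0\succ p_1\succ\dots$ one at a time. By (ii) we can accompany them by addresses $a_0,a_1,\dots$ with $\last(a_i)=p_i$, such that each $H(a_{i+1})$ properly extends $H(a_i)$. We call $p'_i=\last(H(a_i))$ the \emph{reply} to $p_i$. Then
\begin{equation}\label{eq replies}
p'\succeq p'_0\succ p'_1\succ\dots,\qquad\text{and $p'_i$ has the same sign as $p_i$.}
\end{equation}
Our choice of $p_{i+1}$ may depend on the reply $p'_i$.

\subsection{The signed order of a colouring}\label{subsec gadgets}
Fix a proper convergent $3$-colouring $f$. As in the theory of $\Delta^0_2$ partitions (see \cite{selivanov}), we consider the places at which $f$ changes its value.

\begin{definition}
Let $T$ consist of all singletons, and of all finite sets $s$ with at least two elements such that $f(s)\neq f(s\setminus\{\max s\})$.
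\end{definition}

Since $f$ is convergent, $T$ contains no infinite $\sqsubset$-chain. Identify each $s\in T$ with the list of its initial segments that belong to $T$. Together with the empty list, these lists form a tree without infinite paths. Its Kleene-Brouwer order is a well-order $W$ by \cite[Lemma V.1.3]{simpson}. We thus obtain a map $\rho:T\to W$ such that
\begin{equation}\label{eq rho}
s\sqsubset r\quad\text{implies}\quad\rho(r)<\rho(s),\qquad\text{for }s,r\in T.
\end{equation}

We now choose a signed well-order for each colour. Products are ordered lexicographically, with the first coordinate taking priority, and $\infty$ denotes a new largest element.

\begin{definition}\label{def gadgets}
The signed well-orders $G_0,G_1,G_2$ are defined as follows:
\begin{itemize}
    \item $G_2=(W\times\{-,+\})\cup\{\infty\}$, where a pair has the sign given by its second coordinate, and $\infty$ has sign $+$;
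    \item $G_0=(W\times G_2)\cup\{\infty\}$, where all elements have sign $+$;
    \item $G_1=(W\times G_2)\cup\{\infty\}$, where all elements have sign $-$.
\end{itemize}
Let $S=\{(s,w)\mid s\in T,\ w\in G_{f(s)}\}$. The sign of $(s,w)$ is the sign of $w$ in $G_{f(s)}$, and
\[ (r,v)\prec(s,w)\quad\text{iff}\quad s\sqsubset r,\text{ or } s=r\text{ and }v<w. \]
\end{definition}

Along an infinite descending sequence in $S$ the first coordinate would eventually be constant, and the second coordinate would then descend in a well-order. So $S$ is a signed order.

\subsection{The bad sequence}\label{subsec bad}
For $x\in\N$ we let $L_x=L((\{x\},\infty))$.

\begin{proposition}\label{prop bad}
If $x<y$, then $L_x$ does not embed into $L_y$.
\end{proposition}
\begin{proof}
Suppose that it does. We use the replies provided by Lemma \ref{lem reply} to construct an infinite descending sequence in $S$, starting at $(\{x\},\infty)$.

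Let $(s,w)$ be our current position and $(r,v)$ the reply to it. By (\ref{eq replies}), the set $r$ begins with $y$, and from one reply to the next it can only be extended. We write $x\cat r$ for $\{x\}\cup r$, so that $(x\cat r)^{-1}=r$. We maintain the condition
\[ s\sqsubseteq x\cat r. \]
It holds at the start, and it is preserved when $r$ is extended. There are three cases.

\begin{itemize}
    \item Case 1: $f(r)=f(s)$.

    Since $f$ is proper, $f(x\cat r)\neq f(r)=f(s)$. So $f$ changes its value between $s$ and $x\cat r$, and there is $s'\in T$ with $s\sqsubset s'\sqsubseteq x\cat r$. We move to $(s',\infty)$, which is below $(s,w)$.

    \item Case 2: $f(r)\neq f(s)$ and $f(s)\in\{0,1\}$.

    The reply has the same sign as $(s,w)$, and no element of $G_{1-f(s)}$ has this sign. Hence $f(r)=2$ and $v\in G_2$. We move to $(s,(\rho(r),v))$.

    This is below $(s,w)$ if $w=\infty$. Otherwise our previous move was also made by Case 2, so $w=(\rho(r^\circ),v^\circ)$, where $(r^\circ,v^\circ)\succ(r,v)$ is the previous reply. Either $r^\circ\sqsubset r$, and then $\rho(r)<\rho(r^\circ)$ by (\ref{eq rho}), or $r^\circ=r$ and $v<v^\circ$. In both cases $(\rho(r),v)<w$.

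    \item Case 3: $f(r)\neq f(s)$ and $f(s)=2$.

    Let $\delta$ be the sign opposite to that of $(s,w)$. We move to $(s,(\rho(r),\delta))$.

    This is below $(s,w)$ if $w=\infty$. Otherwise our previous move was also made by Case 3, so the first coordinate of $w$ is $\rho(r^\circ)$, where $(r^\circ,v^\circ)\succ(r,v)$ is the previous reply. That move changed our sign, so the two replies have opposite signs. Since $f(r)\in\{0,1\}$, all elements of $G_{f(r)}$ have the same sign, and therefore $r\neq r^\circ$. Thus $r^\circ\sqsubset r$ and $\rho(r)<\rho(r^\circ)$, which gives $(\rho(r),\delta)<w$.
\end{itemize}
So we can always make another move. The construction is recursive in $H$ and the given data, and it produces an infinite descending sequence in $S$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem A}]
If $\SP$ fails, then there is a proper convergent $3$-colouring by Lemma \ref{lem three}. By Proposition \ref{prop bad}, the corresponding sequence $(L_x)_{x\in\N}$ is a counterexample to $\FRA$.
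\end{proof}

\section{Well-foundedness of the Bachmann-Howard notations}\label{section BH}
We now turn to Lemma \ref{lem B}. After recalling the notation system in Subsection \ref{subsec OT}, we treat Cantor normal forms in Subsection \ref{subsec cnf}, using a colouring that looks at only finitely many terms. In Subsection \ref{subsec collapse} we combine this colouring with Proposition \ref{prop least} to handle the collapsing function.

\subsection{The notation system}\label{subsec OT}
We use the system of Rathjen and Weiermann \cite{rathjenweiermann}, in the relativized form of Rathjen and Valencia Vizca\'ino \cite{rvv}.

\begin{definition}\label{def OT}
Let $\Lambda$ be a linear order. The set of terms $\OT_\Lambda$ and its order are generated simultaneously.
\begin{itemize}
    \item The \emph{atoms} are the terms $\Omega$, $\mathfrak E_u$ for $u\in\Lambda$, and $\vartheta\alpha$ for $\alpha\in\OT_\Lambda$. They denote $\varepsilon$-numbers. We write $Z$ for the set of atoms of the form $\vartheta\alpha$.
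    \item The other terms are the sums $\omega^{\alpha_0}+\dots+\omega^{\alpha_{n-1}}$, where $n\geq0$ and $\alpha_0\geq\dots\geq\alpha_{n-1}$ are terms, and where $\alpha_0$ is not an atom if $n=1$. The empty sum is $0$.
\end{itemize}
The \emph{exponent sequence} of a sum is $(\alpha_0,\dots,\alpha_{n-1})$, and that of an atom $k$ is $(k)$. We put $\At(k)=\{k\}$ for an atom $k$, and $\At(\alpha)=\bigcup_i\At(\alpha_i)$ for a sum $\alpha$. Finally, $E(\alpha)=\At(\alpha)\cap Z$.

Two terms that are not both atoms are compared by the lexicographic order of their exponent sequences, in which a proper initial segment is smaller. For atoms we have $\vartheta\alpha<\Omega<\mathfrak E_u$, the terms $\mathfrak E_u$ are ordered as in $\Lambda$, and $\vartheta\alpha<\vartheta\beta$ holds iff either
\begin{itemize}
    \item $\alpha<\beta$ and $z<\vartheta\beta$ for all $z\in E(\alpha)$, or
    \item $\beta<\alpha$ and $\vartheta\alpha\leq z$ for some $z\in E(\beta)$.
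\end{itemize}
\end{definition}

It is standard, and provable in $\RCA$, that this defines a linear order and that
\begin{equation}\label{eq support}
z<\vartheta\alpha\quad\text{for all }z\in E(\alpha).
\end{equation}
The terms of $\OT_\emptyset$ below $\Omega$ form the usual notation system for the Bachmann-Howard ordinal. We write $|\alpha|$ for the number of symbols in the term $\alpha$.

\subsection{A reduction property for Cantor normal forms}\label{subsec cnf}
Our aim is to pass from a descending sequence of terms to a descending sequence of atoms, taking one atom from \emph{every} term. The technique of comparing exponents at the first difference is classical \cite{girard}, and it has been used for adjacent Ramsey theorems in \cite{friedmanpelupessy}. The result of this subsection is close to Freund's proof that $\mathsf{ACA}_0^+$ follows if $\mathbf 3$ is a bqo \cite{freundthree}. We give a direct argument for the form that we need.

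\begin{definition}
If $\alpha$ is $0$ or an atom, let $m(\alpha)=\alpha$ and $h(\alpha)=0$. Otherwise let $m(\alpha)=m(\alpha_0)$ and $h(\alpha)=h(\alpha_0)+1$, where $\alpha_0$ is the first exponent of $\alpha$. We put $\mu(\alpha)=(m(\alpha),h(\alpha))$, and we order these pairs lexicographically.
\end{definition}

Note that $m(\alpha)\in\{0\}\cup\At(\alpha)$.

\begin{lemma}\label{lem mu}
For all terms $\alpha$ and $\beta$:
\begin{enumerate}[label=(\roman*)]
    \item if $\beta$ is an atom and $\alpha<\beta$, then $m(\alpha)<\beta$;
    \item if $\alpha\leq\beta$, then $\mu(\alpha)\leq\mu(\beta)$;
    \item if $\alpha$ is not an atom, then $\mu(\alpha_i)<\mu(\alpha)$ for every exponent $\alpha_i$ of $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We use induction on $|\alpha|$. The claim is clear if $\alpha$ is $0$ or an atom. Otherwise $\alpha<\beta$ gives $\alpha_0<\beta$, and $m(\alpha)=m(\alpha_0)$.

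(ii) We use induction on $|\alpha|+|\beta|$, and we may assume that $0<\alpha<\beta$. If $\beta$ is an atom, we apply (i). Otherwise the first exponents satisfy $\alpha_0\leq\beta_0$, so $\mu(\alpha_0)\leq\mu(\beta_0)$ by the induction hypothesis. Now $\mu(\beta)$ is obtained from $\mu(\beta_0)$ by adding $1$ to the second coordinate. The pair $\mu(\alpha)$ is obtained from $\mu(\alpha_0)$ in the same way, or is equal to it. Hence $\mu(\alpha)\leq\mu(\beta)$.

(iii) By (ii) we have $\mu(\alpha_i)\leq\mu(\alpha_0)<\mu(\alpha)$.
\end{proof}

For $\alpha>\beta$, let $p(\alpha,\beta)$ be the first position at which the exponent sequences of $\alpha$ and $\beta$ differ, where the sequence of $\beta$ may have ended. Let $e(\alpha,\beta)$ be the exponent of $\alpha$ at this position. For $\alpha\leq\beta$ we put $p(\alpha,\beta)=0$ and $e(\alpha,\beta)=0$. Then
\begin{equation}\label{eq exponents}
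\alpha>\beta>\gamma\ \text{ and }\ p(\alpha,\beta)\leq p(\beta,\gamma)\quad\text{imply}\quad e(\alpha,\beta)>e(\beta,\gamma).
\end{equation}
Indeed, let $i=p(\alpha,\beta)$ and $j=p(\beta,\gamma)$. The exponent $\beta_j$ exists and $i\leq j$, so $\alpha_i>\beta_i\geq\beta_j$.

\begin{definition}\label{def kappa}
Let $\vec\sigma=(\sigma_0,\sigma_1,\dots)$ be an arbitrary infinite sequence of terms. We put
\[ \sigma^0_i=\sigma_i,\qquad\sigma^{d+1}_i=e(\sigma^d_i,\sigma^d_{i+1}). \]
Let $d_i$ be the least $d$ such that $\sigma^d_i$ is an atom or $\sigma^{d+1}_i\leq\sigma^{d+1}_{i+1}$. We define
\[ \tau_i=\sigma^{d_i}_i,\qquad p_i=p(\sigma^{d_i}_i,\sigma^{d_i}_{i+1}),\qquad Q_i=(d_i,\ p_i,\ h(\tau_i),\ m(\tau_i)). \]
Finally, $\kappa(\vec\sigma)$ is the least $j\in\{1,2,3,4\}$ such that the $j$-th coordinate of $Q_0$ is greater than that of $Q_1$. If there is no such $j$, then $\kappa(\vec\sigma)=5$.
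\end{definition}

If the condition defining $d_i$ fails at $d$, then $\sigma^d_i$ is not an atom and $\sigma^{d+1}_i\neq0$. So $\sigma^{d+1}_i$ is an exponent of $\sigma^d_i$, and it is a shorter term. It follows that $d_i$ exists, that $d_i\leq|\sigma_i|$, and that $\At(\tau_i)\subseteq\At(\sigma_i)$. It also follows that $\kappa(\vec\sigma)$ is computable from the first $|\sigma_0|+|\sigma_1|+4$ terms of $\vec\sigma$. Note that $\kappa(\sigma_i,\sigma_{i+1},\dots)$ compares $Q_i$ with $Q_{i+1}$.

\begin{lemma}\label{lem reduction}
Suppose that $\sigma_0>\sigma_1>\dots$ and that $\kappa(\sigma_i,\sigma_{i+1},\dots)$ does not depend on $i$. Then there is a sequence of atoms $k_0>k_1>\dots$ with $k_i\in\At(\sigma_i)$ for every $i$.
\end{lemma}
\begin{proof}
We first note that
\begin{equation}\label{eq still descending}
\sigma^d_i>\sigma^d_{i+1}\quad\text{for all }d\leq d_i.
\end{equation}
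For $d=0$ this is the assumption, and for $d>0$ it holds by the minimality of $d_i$.

We claim that for every $i$ some coordinate of $Q_i$ is greater than the same coordinate of $Q_{i+1}$. This is clear if $d_i>d_{i+1}$. Let $d=d_i\leq d_{i+1}$, so that $\tau_i>\sigma^d_{i+1}$ by (\ref{eq still descending}). There are three cases.
\begin{itemize}
    \item Case 1: $d<d_{i+1}$. Then $\tau_{i+1}$ is reached from $\sigma^d_{i+1}$ by passing, one or more times, from a term that is not an atom to one of its exponents. By Lemma \ref{lem mu}(ii) and (iii),
    \[ \mu(\tau_{i+1})<\mu(\sigma^d_{i+1})\leq\mu(\tau_i). \]
    So the third or the fourth coordinate decreases.
    \item Case 2: $d=d_{i+1}$ and $\tau_i$ is an atom. Then $\tau_{i+1}<\tau_i$, and $m(\tau_{i+1})<\tau_i=m(\tau_i)$ by Lemma \ref{lem mu}(i).
    \item Case 3: $d=d_{i+1}$ and $\tau_i$ is not an atom. Then $\sigma^{d+1}_i\leq\sigma^{d+1}_{i+1}$ by the definition of $d_i$, while $\sigma^d_i>\sigma^d_{i+1}>\sigma^d_{i+2}$ by (\ref{eq still descending}). Hence $p_i>p_{i+1}$ by (\ref{eq exponents}).
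\end{itemize}

By the claim, the constant value of $\kappa$ is not $5$, so one fixed coordinate of $Q_i$ is strictly decreasing in $i$. The first three coordinates are natural numbers, so it is the fourth. The terms $k_i=m(\tau_i)$ thus form an infinite descending sequence. None of them is $0$, and hence $k_i\in\At(\tau_i)\subseteq\At(\sigma_i)$.
\end{proof}

\subsection{The collapsing terms}\label{subsec collapse}
For $t=\vartheta\alpha\in Z$ we define the finite set $\Sub(t)\subseteq Z$ by recursion on $|t|$:
\[ \Sub(t)=\{t\}\cup\bigcup_{z\in E(\alpha)}\Sub(z). \]
If $\vartheta\beta\in\Sub(t)$, then $E(\beta)\subseteq\Sub(t)$. By (\ref{eq support}), we have $\max\Sub(t)=t$.

\begin{proposition}\label{prop Z}
Assume $\SP$, and let $\Lambda$ be a well-order. Then $Z$ is well-ordered.
\end{proposition}
\begin{proof}
Suppose that $t_0>t_1>\dots$ is a descending sequence in $Z$. For non-empty finite $s$ with least element $x$, we define $g(s)\in\Sub(t_x)$ by
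\[ g(s)=\begin{cases}
\min\Sub(t_x) & \text{if }s=\{x\},\\
\min\{z\in\Sub(t_x)\mid z>g(s^{-1})\} & \text{otherwise.}
\end{cases} \]
The second minimum exists, since $t_x$ belongs to the set. Let $\sigma(s)$ be the term with $g(s)=\vartheta\sigma(s)$, and put $\sigma(\emptyset)=0$. We define a $6$-colouring by
\[ c(s)=\begin{cases}
0 & \text{if $s$ has fewer than two elements, or }|g(s)|>|g(s^{-1})|,\\
\kappa(\sigma(s),\sigma(s^{-1}),\sigma(s^{-2}),\dots) & \text{otherwise.}
\end{cases} \]

We first check that $c$ is convergent. Let $X=\{x_0<x_1<\dots\}$ be infinite, and apply Proposition \ref{prop least} to the sets $F_i=\Sub(t_{x_i})$. In the notation of that proposition, $g(X[n+1]^{-i})=g^n_i$ for $i\leq n$. So for each $i$ these terms stabilize at a term $g_i=\vartheta\sigma_i$. Since $\kappa$ depends on only finitely many terms, $c(X[n])$ stabilizes as well. The same applies to the shifts of $X$, and we obtain
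\begin{equation}\label{eq limit colour}
c(X^{-i})=\begin{cases}
0 & \text{if }|g_i|>|g_{i+1}|,\\
\kappa(\sigma_i,\sigma_{i+1},\dots) & \text{otherwise.}
\end{cases}
\end{equation}

By $\SP$ we can fix $X$ so that the value (\ref{eq limit colour}) does not depend on $i$. This value is not $0$, as lengths cannot decrease forever. Hence $|g_i|\leq|g_{i+1}|$ for all $i$.

We claim that $\sigma_i>\sigma_{i+1}$ for all $i$. Let $z\in E(\sigma_i)$. Then $z\in F_i$, and $z<g_i$ by (\ref{eq support}). Property 1 of Proposition \ref{prop least} gives $z\leq g_{i+1}$. Moreover $z\neq g_{i+1}$, because $|z|<|g_i|\leq|g_{i+1}|$. So all elements of $E(\sigma_i)$ are below $g_{i+1}=\vartheta\sigma_{i+1}$. If we had $\sigma_i\leq\sigma_{i+1}$, then Definition \ref{def OT} would give $g_i\leq g_{i+1}$, contrary to property 1. This proves the claim.

Lemma \ref{lem reduction} now provides atoms $k_0>k_1>\dots$ with $k_i\in\At(\sigma_i)$. The atoms outside $Z$ lie above $Z$ and have order type $1+\Lambda$, which is a well-order. So there is $j$ such that $k_i\in Z$ for all $i\geq j$. For these $i$ we have $k_i\in E(\sigma_i)\subseteq F_i$. Property 2 of Proposition \ref{prop least} yields $g_j\leq k_j$, whereas $k_j<g_j$ by (\ref{eq support}). This is a contradiction.
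\end{proof}

\begin{proof}[Proof of Lemma \ref{lem B}]
Assume $\SP$ and let $\Lambda$ be a well-order. By Proposition \ref{prop Z} the atoms are well-ordered, since they have order type $Z+1+\Lambda$. Suppose that $\alpha_0>\alpha_1>\dots$ is a descending sequence in $\OT_\Lambda$. For $s=\{x_0<\dots<x_{n-1}\}$ let
\[ c(s)=\kappa(\alpha_{x_0},\dots,\alpha_{x_{n-1}},0,0,\dots). \]
This colouring is convergent, with $c(X)=\kappa(\alpha_{x_0},\alpha_{x_1},\dots)$ for $X=\{x_0<x_1<\dots\}$. By $\SP$ there is an $X$ for which the sequence $(\alpha_{x_i})_{i\in\N}$ satisfies the assumptions of Lemma \ref{lem reduction}. We obtain an infinite descending sequence of atoms, which is impossible.
\end{proof}

\section{The strength of Fra\"iss\'e's conjecture}\label{section consequences}
It remains to combine Lemmas \ref{lem A} and \ref{lem B} with the following published results.
\begin{enumerate}[label=(R\arabic*)]
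    \item Over $\RCA$, $\FRA$ implies $\ATR$ \cite{shore,freundmanca}. We only use that it implies $\ACA$.
    \item Over $\RCA$, every set is contained in a countable coded $\omega$-model of $\BI$ if and only if $\OT_\Lambda$ is a well-order for every well-order $\Lambda$ \cite{rvv}.
    \item Over $\ATR$, if $\mathbf 3$ is a $\Delta^0_2$-bqo, then $\FRA$ holds \cite{montalbanpi}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm main}]
Assume $\FRA$. By (R1) we have $\ACA$. By Lemmas \ref{lem A} and \ref{lem B}, $\OT_\Lambda$ is a well-order for every well-order $\Lambda$. The case $\Lambda=\emptyset$ shows that the Bachmann-Howard ordinal is well-founded. By (R2), every set is contained in a countable coded $\omega$-model of $\BI$.

Thus $\RCA+\FRA$ proves the consistency of $\BI$. By G\"odel's second incompleteness theorem, $\FRA$ is not provable in $\BI$, nor in its subtheory $\ATR$.
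\end{proof}

\begin{proof}[Proof of Theorem \ref{thm equiv}]
Statements 2 and 3 are equivalent by Lemma \ref{lem three}, and 1 implies 2 by Lemma \ref{lem A}.

Assume 2. By Lemma \ref{lem B} and (R2), every set lies in a countable coded $\omega$-model of $\BI$. This gives $\ATR$. Indeed, given a well-order and a set parameter, take such a model containing both. The model satisfies $\ATR$ and regards the order as a well-order, so it contains the required hierarchy. Since 3 also holds, $\FRA$ follows by (R3).
\end{proof}

\begin{remark}
The unprovability of $\FRA$ does not depend on (R1)--(R3). Both $\ATR$ and $\BI$ contain $\ACA$, and neither proves that the Bachmann-Howard ordinal is well-founded. So Lemma \ref{lem A} and the case $\Lambda=\emptyset$ of Lemma \ref{lem B} suffice.
\end{remark}

\begin{corollary}\label{cor consequences}
The following hold:
\begin{enumerate}
    \item $\RCA+\FRA$ proves every $\Pi^1_2$ theorem of $\BI$. In particular, it proves Kruskal's tree theorem.
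    \item There is an $\omega$-model of $\BI$ in which $\FRA$ fails.
    \item $\BI$ does not prove that $\mathbf 3$ is a $\Delta^0_2$-bqo.
\end{enumerate}
\end{corollary}
\begin{proof}
1. Suppose that $\BI$ proves $\forall Y\,\exists Y'\,\varphi(Y,Y')$, with $\varphi$ arithmetical. Given $Y$, Theorem \ref{thm main} provides an $\omega$-model of $\BI$ containing $Y$. It contains a witness $Y'$, and $\varphi$ is absolute. Kruskal's theorem is a $\Pi^1_1$ theorem of $\BI$ by \cite{rathjenweiermann}.

2. By Friedman's $\omega$-model incompleteness theorem \cite[Theorem VIII.5.6]{simpson}, some $\omega$-model of $\BI$ satisfies that there is no countable coded $\omega$-model of $\BI$. By Theorem \ref{thm main}, $\FRA$ fails in it.

3. This follows from Theorems \ref{thm main} and \ref{thm equiv}.
\end{proof}

In particular, $\RCA+\FRA$ lies strictly above all the fragments of $\BI$ classified in \cite{pakhomovlazar} with respect to consistency strength.

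\section{Conclusion and Future Work}
We have shown that $\FRA$ is impredicative, but we have not determined its exact strength. Theorem \ref{thm main} and the results of \cite{freundI,fkm} place it between two well-ordering principles, those for $\Lambda\mapsto\OT_\Lambda$ and for $\Lambda\mapsto\psi(\Gamma_{\Omega+\Lambda})$. By Theorem \ref{thm equiv}, closing this gap is now a question about the principle $\SP$ alone.

The proof of Proposition \ref{prop Z} uses Cantor normal forms only through Lemma \ref{lem reduction}. A version of that lemma for larger systems of terms, such as initial parts of the Veblen hierarchy above $\Omega$, would therefore raise the lower bound. It would also be natural to study the shift principle at higher levels of the Borel hierarchy, where Proposition \ref{prop least} could be applied several times.

Finally, the restriction of $\FRA$ to finite Hausdorff rank is predicative \cite{marconemontalban}. It would be interesting to find the least rank at which the restricted statement ceases to be provable in $\ATR$.

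\section*{Use of AI}
The proofs and the text of this paper were produced by an AI system. They have not been refereed or formally verified.

\begin{thebibliography}{99}
\bibitem{clote} P. Clote. The metamathematics of Fra\"iss\'e's order type conjecture. In \emph{Recursion Theory Week}, Lecture Notes in Mathematics 1432, Springer, 1990, 41--56.

\bibitem{fraisse} R. Fra\"iss\'e. Sur la comparaison des types d'ordres. \emph{C. R. Acad. Sci. Paris} 226 (1948), 1330--1331.

\bibitem{freundthree} A. Freund. On the logical strength of the better quasi order with three elements. \emph{Trans. Amer. Math. Soc.} 376 (2023), 6709--6727.

\bibitem{freundI} A. Freund. Fra\"iss\'e's conjecture, partial impredicativity and well-ordering principles, part I. arXiv preprint, 2024.

\bibitem{fkm} A. Freund, K. W. Kowalik and D. Manca. Fra\"iss\'e's conjecture, partial impredicativity and well-ordering principles, part II. arXiv:2609.12581, 2026.

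\bibitem{freundmanca} A. Freund and D. Manca. Weak well orders and Fra\"iss\'e's conjecture. \emph{J. Symb. Log.}, published online 2023.

\bibitem{friedmanpelupessy} H. Friedman and F. Pelupessy. Independence of Ramsey theorem variants using $\varepsilon_0$. \emph{Proc. Amer. Math. Soc.} 144 (2016), 853--860.

\bibitem{girard} J.-Y. Girard. \emph{Proof Theory and Logical Complexity}, volume 1. Bibliopolis, 1987.

\bibitem{kst} A. S. Kechris, S. Solecki and S. Todorcevic. Borel chromatic numbers. \emph{Adv. Math.} 141 (1999), 1--44.

\bibitem{laver} R. Laver. On Fra\"iss\'e's order type conjecture. \emph{Ann. of Math.} 93 (1971), 89--111.

\bibitem{marconemontalban} A. Marcone and A. Montalb\'an. On Fra\"iss\'e's conjecture for linear orders of finite Hausdorff rank. \emph{Ann. Pure Appl. Logic} 160 (2009), 355--367.

\bibitem{montalbanjullien} A. Montalb\'an. Equivalence between Fra\"iss\'e's conjecture and Jullien's theorem. \emph{Ann. Pure Appl. Logic} 139 (2006), 1--42.

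\bibitem{montalbanopen} A. Montalb\'an. Open questions in reverse mathematics. \emph{Bull. Symb. Log.} 17 (2011), 431--454.

\bibitem{montalbanpi} A. Montalb\'an. Fra\"iss\'e's conjecture in $\Pi^1_1$-comprehension. \emph{J. Math. Log.} 17 (2017), 1750006.

\bibitem{nashwilliams} C. St. J. A. Nash-Williams. On well-quasi-ordering finite trees. \emph{Proc. Cambridge Philos. Soc.} 59 (1963), 833--835.

\bibitem{pakhomovlazar} F. Pakhomov and V. Lazar. A reflection calculus for Bar Induction and the linearity of consistency strength ordering. arXiv:2610.20115, 2026.

\bibitem{rvv} M. Rathjen and P. F. Valencia Vizca\'ino. Well-ordering principles and bar induction. In \emph{Gentzen's Centenary: The Quest for Consistency}, Springer, 2015, 533--561.

\bibitem{rathjenweiermann} M. Rathjen and A. Weiermann. Proof-theoretic investigations on Kruskal's theorem. \emph{Ann. Pure Appl. Logic} 60 (1993), 49--88.

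\bibitem{selivanov} V. L. Selivanov. Hierarchies of $\Delta^0_2$-measurable $k$-partitions. \emph{Math. Log. Q.} 53 (2007), 446--461.

\bibitem{shore} R. A. Shore. On the strength of Fra\"iss\'e's conjecture. In \emph{Logical Methods}, Birkh\"auser, 1993, 782--813.

\bibitem{simpson} S. G. Simpson. \emph{Subsystems of Second Order Arithmetic}, second edition. Cambridge University Press, 2009.
\end{thebibliography}
\end{document}
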